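\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ii}{\mathrm i}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\erf}{\operatorname{erf}}

\begin{document}

\title{Heat equation and cutoff for Rudvalis card shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study shuffles whose moves rotate the deck and rearrange boundedly many cards near its ends. They include the generalized Rudvalis shuffle of Gon\c calves, Jara, Marinho and Moreira, whose hydrodynamic limit was known in the time scales $n$ and $n^2$. We derive the limit in all time scales up to $n^3$, where it becomes a heat equation in a rotating frame, with a computable diffusion coefficient $D$. We then prove that the full deck has cutoff at time $n^3\log n/(8\pi^2D)$, with a window of order $n^3$, and we find the profile. The profile is Gaussian if the rotation is deterministic, and it is given by a Bessel function if the rotation is random. This extends Jiang's recent theorem on the original Rudvalis shuffle to all nondegenerate generalized Rudvalis shuffles, to the symmetric shuffle of Diaconis and Saloff-Coste, and to the top to bottom-$k$ shuffles with fixed $k$.
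\end{abstract}

\maketitle

\section{Introduction}

The hydrodynamic equation of an interacting particle system describes its slowest observables \cite{KL}, so it should predict how long the system takes to reach equilibrium. To confirm the prediction one has to find the time scale in which the equation dissipates, and then show that no other information survives.

The model case is the symmetric exclusion process on the cycle $\bb Z_n$, whose density follows the heat equation in the time scale $n^2$. Lacoin \cite{Lacoin} proved that it mixes abruptly, with a Gaussian profile, when the first Fourier mode of the density drops to the size of its equilibrium fluctuations. For the underlying card shuffle, the interchange process on the cycle, cutoff was proved only recently by Defant \cite{Defant}.

In the \emph{Rudvalis shuffle} \cite{Diaconis}, the top card goes to one of the two bottom positions, chosen by a fair coin. Hildebrand \cite{Hildebrand} showed that $O(n^3\log n)$ steps mix the deck. Diaconis and Saloff-Coste \cite{DSC93,DSC95} studied variants, including a symmetric one, and Wilson \cite{Wilson} proved lower bounds of order $n^3\log n$, with explicit constants, for the shuffle and two of these variants. Goel \cite{Goel} and Jonasson \cite{Jonasson} considered insertions among the bottom $k$ positions. Gon\c calves, Jara, Marinho and Moreira \cite{GJMM} introduced a four-parameter family in continuous time and coloured its cards black and red. They showed that the density of black cards solves a transport equation in the time scale $n$ and, for symmetric or weakly asymmetric rates, a stochastic transport equation in the time scale $n^2$. Both limits are rigid rotations of the initial profile, so they do not yet show any mixing. The closest work to ours is by Jiang \cite{Jiang}, who proved cutoff at $n^3\log n/(8\pi^2)$, with a Gaussian profile, for the original shuffle in discrete time. That proof writes $n$ steps as a deterministic sweep of averaging projections, and uses the octopus inequality and the representations of $S_n$. To our knowledge, cutoff was open for the other shuffles just mentioned.

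In this work we treat these models together, as \emph{local shuffles}. We obtain the hydrodynamic limit uniformly up to times of order $n^3$, where a heat equation appears (Theorem \ref{thm:hydro}). Our main result, Theorem \ref{thm:cutoff}, says that this equation determines the mixing of the whole deck. It gives the cutoff time, the window and the profile, and it requires neither reversibility nor a deterministic rotation. When the rotation is random, the phase of the first Fourier mode is lost and the profile is no longer Gaussian. For example, the symmetric shuffle of Diaconis and Saloff-Coste has cutoff at $n^3\log n/\pi^2$, with the Bessel profile \eqref{eq:Psi}.

Several ideas come from earlier work. Following Defant \cite{Defant}, we expose the cards in a random order, condition on the trajectories of the exposed cards, and use the chain rule for the entropy; related conditionings go back to Morris \cite{Morris}. Exchanging two cards when they first meet is a classical coupling \cite{Aldous}, used recently in \cite{JiangOver}. Correctors are a standard tool \cite{KV}. The comparison with a measure tilted by the slowest mode is in the spirit of \cite{Lacoin,GJMMe,Jiang}. Our main addition is the $L^2$ smoothing estimate of Lemma \ref{lem:smooth}. It reduces the conditional law of a card to finitely many Fourier modes, and it needs only the mean meeting time of two cards. As a result, all the dynamical estimates concern one or two cards, and they are precise enough to give the entropy of the deck up to $o(1)$.

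The paper has the following structure. Section \ref{s2} contains the definitions and the results. In Section \ref{s3} we analyse the motion of two cards and derive the hydrodynamic limit. In Section \ref{s4} we deduce the cutoff from an estimate on the conditional law of one card, which is proved in Section \ref{s5}. In Section \ref{s6} we compute the diffusion coefficients of the examples.

\section{Notation and results}\label{s2}

\subsection{Local shuffles}
The positions in the deck are the points of $\bb Z_n=\bb Z/n\bb Z$, with $1$ at the top and $n=0$ at the bottom. We identify $\bb Z_n$ with the integers in $(-n/2,n/2]$, so that $|x|$ is the distance to $0$ along the cycle. We write $e_k(x)=e^{2\pi\ii kx/n}$.

\begin{definition}
A \emph{local move} is a bijection $g:\bb Z\to\bb Z$ such that, for some integer $\omega(g)$, the function $\Delta_g(x):=g(x)-x+\omega(g)$ has finite support.
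\end{definition}

The local moves form a group $\bb G$, generated by the shift $R(x)=x-1$ and the transposition $\tau=(0\;1)$. Note that $\sum_x\Delta_g(x)=0$. For large $n$, a move $g$ acts on the deck by sending the card at $x\in\bb Z_n$ to $gx:=x+\Delta_g(x)-\omega(g)$. For any fixed finite set of moves and large $n$, this action respects products, and $\Delta_{gh}(x)=\Delta_g(hx)+\Delta_h(x)$.

Fix a finite set $\mc S\subset\bb G$ and probability measures $p_n$ on $\mc S$ which converge to a measure $p$. Let $g_1,g_2,\dots$ be independent with law $p_n$. The \emph{local shuffle} is the walk $X_t=g_t\cdots g_1$ on $S_n$. Thus $X_t(j)$ is the position at time $t$ of the card which started at $j$. We use two hypotheses.
\begin{itemize}
\item[(G)] The support of $p$ generates $\bb G$.
\item[(T)] For some $N\ge1$, the support of the convolution power $p^{*N}$ generates $\bb G$ and contains two moves $g_*$ and $g_*\tau_*$, where $\tau_*$ is a transposition.
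\end{itemize}
Clearly (T) implies (G). If $p$ is symmetric and charges the identity, the two are equivalent. Under (G) and for large $n$, the walk is irreducible, and its stationary law is the uniform measure $U_n$. We always take $n$ large. Constants $C$ may depend on $\mc S$, on $p$ and on the fixed parameters in the statements, but not on $n$.

\subsection{The moving frame}
The net rotation of the deck and the positions in the frame which follows it are
\[
W_t=\sum_{i=1}^t\omega(g_i),\qquad Y_t(j)=X_t(j)+W_t\in\bb Z_n .
\]
Then $Y_t(j)=j+\widetilde Y_t(j)$ modulo $n$, where $\widetilde Y_t(j)=\sum_{i=1}^t\Delta_{g_i}(X_{i-1}(j))\in\bb Z$. We define
\begin{equation}\label{eq:defD}
D_n=\lim_{t\to\infty}\frac n{2t}\,\bb E\big[\widetilde Y_t(j)^2\big],\qquad \lambda_n=\frac{4\pi^2D_n}{n^3}.
\end{equation}
Lemma \ref{lem:corr} shows that, under (G), the limit exists, does not depend on $j$, and satisfies $C^{-1}\le D_n\le C$. It also expresses $D_n$ through a linear system.

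\subsection{Hydrodynamic limit}
Let $\eta_0\in\{0,1\}^{\bb Z_n}$ be the indicator of the black cards. Their empirical measure on the unit torus $\bb T$ is
\[
\pi^n_t=\frac1n\sum_{j\in\bb Z_n}\eta_0(j)\,\delta_{X_t(j)/n}.
\]
We use the Sobolev norm $\|\mu\|_{-m}^2=\sum_{k\in\bb Z}(1+4\pi^2k^2)^{-m}|\int e^{2\pi\ii ku}\mu(du)|^2$. Let $\mathsf S_t=e^{t\partial_u^2}$ be the heat semigroup on $\bb T$, and let $\Theta_v$ be the rotation which sends a density $\varrho$ to $\varrho(\cdot+v)$.

\begin{theorem}\label{thm:hydro}
Assume \emph{(G)}. For every $A>0$ and $m>1/2$,
\[
\lim_{n\to\infty}\max_{\eta_0}\ \bb E\Big[\max_{t\le An^3}\big\|\pi^n_t-\Theta_{W_t/n}\,\mathsf S_{D_nt/n^3}\,\pi^n_0\big\|_{-m}^2\Big]=0 .
\]
\end{theorem}

\subsection{Cutoff}
Let $\mathfrak d_n(t)=\|\Law(X_t)-U_n\|_{\TV}$, and let $t_{\rm mix}(\varepsilon)$ be the first time at which $\mathfrak d_n(t)\le\varepsilon$. For $y\in S_n$ set
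\[
Z(y)=\frac1{\sqrt n}\sum_{j\in\bb Z_n}e_1\big(y(j)-j\big).
\]
For $r>0$, let $\nu_{n,r}$ and $\bar\nu_{n,r}$ be the probability measures on $S_n$ proportional to $e^{2r\re Z}$ and to $I_0(2r|Z|)$, respectively. Here $I_0(x)=\int_0^1e^{x\cos2\pi u}du$ is the modified Bessel function. Finally, let
\begin{equation}\label{eq:Psi}
\Psi(r)=\frac12\int_0^\infty\big|e^{-r^2}I_0(2r\sqrt u)-1\big|\,e^{-u}\,du .
\end{equation}
This is the total variation distance between the laws of $|G+r|$ and $|G|$, where $G$ is a complex Gaussian variable with density $\pi^{-1}e^{-|z|^2}$. In particular $\Psi(r)\to1$ as $r\to\infty$.

\begin{theorem}\label{thm:cutoff}
Assume \emph{(T)}. Fix $s\in\bb R$, put $r=e^{-s}$, and let $t_n$ be integers such that
\[
t_n=\frac{n^3}{8\pi^2D_n}\big(\log n+2s+o(1)\big).
\]
\begin{enumerate}
\item We have $\bb E\,\|\Law(Y_{t_n}\mid W_{t_n})-\nu_{n,r}\|_{\TV}\to0$.
\item If $\omega$ is constant on the support of each $p_n$, then $\mathfrak d_n(t_n)\to\erf(r/2)$.
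\item If $\omega$ is not constant on the support of $p$, then $\|\Law(X_{t_n})-\bar\nu_{n,r}\|_{\TV}\to0$ and $\mathfrak d_n(t_n)\to\Psi(r)$.
\item In all cases, the limit points of $\mathfrak d_n(t_n)$ lie in $[\Psi(r),\erf(r/2)]$. Hence, for every $\varepsilon\in(0,1)$,
\[
t_{\rm mix}(\varepsilon)=\frac{n^3\log n}{8\pi^2D_n}+O(n^3).
\]
\end{enumerate}
\end{theorem}

\subsection{The generalized Rudvalis shuffle}
The shuffle of \cite{GJMM} runs in continuous time. Its rates $a_n,b_n,c_n,d_n\in[0,1]$ converge to $a,b,c,d$ and correspond to the moves
\begin{equation}\label{eq:moves}
R\tau\ \ (\text{top to position }n-1),\quad R\ \ (\text{top to bottom}),\quad R^{-1}\ \ (\text{bottom to top}),\quad (1\;2).
\end{equation}
We call it \emph{nondegenerate} if $(a+d)(b+c)>0$, which is exactly the condition for the limiting rates to be irreducible on $S_n$. With $q=a+b$, define
\begin{equation}\label{eq:D}
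\mathbf D(a,b,c,d)=
\begin{cases}
a+\dfrac{qd}{q+d}+\dfrac{a(q-c)}{ac+bq}\Big(a+\dfrac{cd}{q+d}\Big),&\text{if }q\ge c,\\[3mm]
a+\dfrac{d}{c+d}\Big(c+\dfrac{a(c-q)}{c}\Big),&\text{if }q\le c .
\end{cases}
\end{equation}
The two expressions agree when $q=c$. In the next statement, $\pi^n$ and $W$ refer to the continuous-time process.

\begin{corollary}\label{cor:cont}
Consider a nondegenerate generalized Rudvalis shuffle.
\begin{enumerate}
\item Let $m>1/2$, and suppose that the initial colouring, independent of the moves, is such that $\pi^n_0$ converges weakly in probability to $\varrho_0(u)du$. Then, in probability, in $\|\cdot\|_{-m}$ and locally uniformly in $t$,
\[
\Theta_{-W_{tn^\beta}/n}\,\pi^n_{tn^\beta}\longrightarrow
\begin{cases}\varrho_0,&\text{if }0<\beta<3,\\ \varrho_t,&\text{if }\beta=3,\end{cases}
\]
where $\varrho_t$ solves $\partial_t\varrho=\mathbf D(a,b,c,d)\,\partial_u^2\varrho$ with initial condition $\varrho_0$.
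\item At time $n^3(\log n+2s)/(8\pi^2\mathbf D(a_n,b_n,c_n,d_n))$, the total variation distance between the law of the deck and $U_n$ converges to $\Psi(e^{-s})$.
\end{enumerate}
\end{corollary}

For nondegenerate rates, part (1) contains the two hydrodynamic limits of \cite{GJMM}, which were stated for $m>3/2$ and $m>5/2$. Indeed, $W_{tn}/n\to(a+b-c)t$, and if $a_n+b_n-c_n=\gamma/n$ then $W_{tn^2}/n$ converges in law to $\gamma t+\sqrt{2c}\,\mc B_t$, with $\mc B$ a Brownian motion. Rotating $\varrho_0$ by these amounts gives the solutions of the two transport equations.

\begin{corollary}\label{cor:disc}
For each of the following discrete-time shuffles, $\mathfrak d_n\big(\lfloor n^3(\log n+2s)/(8\pi^2D)\rfloor\big)$ converges to the indicated limit.
\begin{enumerate}
\item The symmetric shuffle, uniform on $\{\mathrm{id},R,R^{-1},(1\;2)\}$: $D=1/8$, with limit $\Psi(e^{-s})$.
\item The biased Rudvalis shuffle, with $p(R\tau)=a=1-p(R)\in(0,1)$: $D=a/(1-a)$, with limit $\erf(e^{-s}/2)$.
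\item The top to bottom-$k$ shuffle with fixed $k\ge2$, which inserts the top card uniformly among the bottom $k$ positions: $D=k(k-1)/2$, with limit $\erf(e^{-s}/2)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The case $a=1/2$ of item \emph{(2)} is the total variation result of \cite{Jiang}. That paper also finds the limit of the $\chi^2$ distance, which we do not consider. Lower bounds for these examples are in \cite{Wilson,Goel,Jonasson}; our contribution is the sharp upper bound and the profile. The discrete-time walk which is uniform on $\{R,(1\;2)\}$ does not satisfy \emph{(T)}, for parity reasons, and only its lazy and continuous-time versions are covered by Theorem \ref{thm:cutoff}.
\end{remark}

\section{Hydrodynamic limit}\label{s3}

In this section we assume (G) and prove Theorem \ref{thm:hydro}. We first bound the solutions of Poisson equations for one and two cards. Then we construct a corrector and show that two cards diffuse almost independently in the moving frame. We fix $\rho$ such that $[-\rho,\rho]$ contains the support of $\Delta_g$ for all $g\in\mc S$.

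\subsection{Poisson equations}
Let $\Lambda_1=\bb Z_n$, and let $\Lambda_2$ be the set of ordered pairs of distinct positions. On either set, $Pf(z)=\sum_gp_n(g)f(gz)$ is an irreducible doubly stochastic kernel. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the counting measure. The Dirichlet form is
\[
\mc E(f)=\sum_zf(z)(I-P)f(z)=\frac12\sum_gp_n(g)\|f\circ g-f\|_2^2 .
\]
By (G), both $R$ and $\tau$ are fixed words in the support of $p$ and its inverses. Hence $\|f\circ R-f\|_2^2+\|f\circ\tau-f\|_2^2\le C\mc E(f)$. Let $\dist$ be the distance in the graph with edges $\{z,Rz\}$ and $\{z,\tau z\}$. The Cauchy--Schwarz inequality along a shortest path gives
\begin{equation}\label{eq:path}
\big(f(z)-f(z')\big)^2\le C\dist(z,z')\,\mc E(f).
\end{equation}
The move $R\tau$ fixes $0$ and rotates the other $n-1$ positions by one step. Therefore, on $\Lambda_2$,
\begin{equation}\label{eq:dist}
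\dist\big((x,y),(0,1)\big)\le|x|+2|y-x| .
\end{equation}
In particular both graphs have diameter at most $Cn$.

\begin{lemma}\label{lem:poisson}
Let $F$ be a real function on $\Lambda_1$ or $\Lambda_2$ with average $\bar F$, and let $(I-P)\psi=F-\bar F$. Then $\osc\psi\le Cn\|F\|_1$ and $\mc E(\psi)\le Cn\|F\|_1^2$. Moreover, for all $T$ and $z$,
\begin{equation}\label{eq:occ}
\Big|\sum_{t<T}P^tF(z)-T\bar F\Big|\le Cn\|F\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\mc E(\psi)=\sum_z(\psi(z)-\bar\psi)F(z)\le\|F\|_1\osc\psi$, while $(\osc\psi)^2\le Cn\mc E(\psi)$ by \eqref{eq:path}. This gives the first two bounds. The left side of \eqref{eq:occ} equals $|\psi(z)-P^T\psi(z)|$.
\end{proof}

\subsection{The corrector}
The function $V=\sum_gp_n(g)\Delta_g$ has zero sum, so there is $\chi:\bb Z_n\to\bb R$ with $(I-P)\chi=V$. Define
\[
\xi_g(x)=\Delta_g(x)+\chi(gx)-\chi(x),\qquad\Gamma(x)=\sum_gp_n(g)\xi_g(x)^2 .
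\]
Then $\sum_gp_n(g)\xi_g(x)=0$ for all $x$. Consequently
\begin{equation}\label{eq:mart}
M_t(j)=\widetilde Y_t(j)+\chi(X_t(j))-\chi(j)=\sum_{i=1}^t\xi_{g_i}(X_{i-1}(j))
\end{equation}
is a martingale, with predictable quadratic variation $\sum_{i<t}\Gamma(X_i(j))$.

\begin{lemma}\label{lem:corr}
For all $x\in\bb Z_n$ and $g\in\mc S$,
\begin{equation}\label{eq:decay}
|\chi(x+1)-\chi(x)|+|\xi_g(x)|\le\frac C{1+|x|}.
\end{equation}
In particular $\osc\chi\le C\log n$. Moreover, $D_n=\frac12\sum_x\Gamma(x)$ and $C^{-1}\le D_n\le C$.
\end{lemma}

\begin{proof}
Since $V$ is bounded and supported in $[-\rho,\rho]$, \eqref{eq:path} gives
\[
\mc E(\chi)=\sum_xV(x)\big(\chi(x)-\chi(0)\big)\le C\mc E(\chi)^{1/2}.
\]
Thus $\mc E(\chi)\le C$, and the increments of $\chi$ are bounded. Let $P_0f(x)=\sum_gp_n(g)f(x-\omega(g))$. The function $(I-P_0)\chi=V+(P-P_0)\chi$ is bounded, is supported in $[-\rho,\rho]$ and has zero sum. It therefore equals $Q(x)-Q(x-1)$, with $Q$ bounded and supported in $[-\rho,\rho]$. Taking Fourier transforms on $\bb Z_n$, we find that $\chi(\cdot+1)-\chi$ is the convolution of $Q$ with
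\[
\kappa(x)=\frac1n\sum_{k=1}^{n-1}\mathfrak m\Big(\frac{2\pi k}n\Big)e_k(x),\qquad\text{where}\quad
\mathfrak m(\theta)=\frac{2\cos\theta-2}{1-\sum_gp_n(g)e^{-\ii\theta\omega(g)}}.
\]
The integers $\omega(g)$, for $g$ in the support of $p$, generate $\bb Z$. Hence the real part of the denominator is at least $C^{-1}(1-\cos\theta)$, and $|\mathfrak m|\le C$ on $(0,2\pi)$. The real and imaginary parts of $\mathfrak m$ are quotients of trigonometric polynomials of bounded degree, so they have boundedly many intervals of monotonicity. It follows that the total variation of $\mathfrak m$ is at most $C$. For $x\ne0$ the partial sums of $\sum_ke_k(x)$ are bounded by $n/|x|$, and summation by parts yields $|\kappa(x)|\le C/(1+|x|)$. This proves \eqref{eq:decay}.

The formula for $D_n$ follows from \eqref{eq:mart} and \eqref{eq:occ}, and the upper bound follows from \eqref{eq:decay}. For the lower bound, note that $\xi_{gh}=\xi_g\circ h+\xi_h$. Writing $R$ and $\tau$ as words as before, we obtain $\|\xi_R\|_2^2+\|\xi_\tau\|_2^2\le CD_n$. On the other hand, $\xi_\tau(0)+\xi_R(1)=1$.
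\end{proof}

\subsection{The motion of two cards}

\begin{proposition}\label{prop:two}
Fix $A>0$. For all $T\le An^3$, all $x\ne y$ and all $k,l\in\bb Z$,
\[
\Big|\bb E\big[e_k(Y_T(x)-x)\,e_l(Y_T(y)-y)\big]-e^{-(k^2+l^2)\lambda_nT}\Big|\le C(1+|k|+|l|)^3n^{-1/2}.
\]
\end{proposition}

We use the following quantitative form of the martingale central limit theorem, which is proved after the proposition.

\begin{lemma}\label{lem:clt}
Let $M$ be a real martingale with $M_0=0$ and increments bounded by $\epsilon\le1$, and let $\langle M\rangle$ be its predictable quadratic variation. For every $v\ge0$,
\[
\big|\bb E e^{\ii M_T}-e^{-v/2}\big|\le C\epsilon v+\epsilon^2+\bb E|\langle M\rangle_T-v| .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Put $w=1+|k|+|l|$. We may assume $w\le n^{1/6}$. Let $M_t=\frac{2\pi}n(kM_t(x)+lM_t(y))$ and $v=2(k^2+l^2)\lambda_nT\le Cw^2$. The increments of $M$ are bounded by $Cw/n$. By \eqref{eq:mart}, the expectation in the statement differs from $\bb Ee^{\ii M_T}$ by at most $Cw\log n/n$. By Lemma \ref{lem:clt}, it is enough to show that
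\begin{equation}\label{eq:qv}
\bb E|\langle M\rangle_T-v|\le Cw^2n^{-1/2}.
\end{equation}

We start with the diagonal terms. Let $(I-P)\psi=\Gamma-2D_n/n$. By Lemma \ref{lem:poisson}, $\osc\psi\le Cn$ and $\mc E(\psi)\le Cn$. The sum $\sum_{t<T}\Gamma(X_t(x))-2D_nT/n$ equals $\psi(x)-\psi(X_T(x))$ plus a martingale. The second moment of this martingale is at most $\sum_{t<T}P^tF(x)$, where
\[
F=\sum_gp_n(g)(\psi\circ g-\psi)^2,\qquad\|F\|_1=2\mc E(\psi)\le Cn.
\]
By \eqref{eq:occ}, this is at most $Cn^3$. Hence
\[
\bb E\Big|\sum_{t<T}\Gamma(X_t(x))-\frac{2D_nT}n\Big|\le Cn^{3/2},
\]
and the same holds for $y$.

By \eqref{eq:decay}, the cross variation of $M(x)$ and $M(y)$ is bounded by $C\sum_{t<T}F(X_t(x),X_t(y))$, where now $F(x',y')=(1+|x'|)^{-1}(1+|y'|)^{-1}$. Since $\|F\|_1\le C\log^2n$, \eqref{eq:occ} on $\Lambda_2$ bounds the mean of this sum by $Cn\log^2n$. Multiplying these estimates by $Cw^2/n^2$ gives \eqref{eq:qv}.
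\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
Let $\sigma$ be the last $t\le T$ with $\langle M\rangle_t\le v$. It is a stopping time, because $\langle M\rangle$ is predictable. Put $F_t=\exp\{\ii M_t-(v-\langle M\rangle_t)/2\}$, so that $|F_t|\le1$ for $t\le\sigma$. On $\{t<\sigma\}$, Taylor's formula bounds the conditional mean of $F_{t+1}-F_t$ by $C\epsilon(\langle M\rangle_{t+1}-\langle M\rangle_t)$ in modulus. Thus $|\bb EF_\sigma-e^{-v/2}|\le C\epsilon v$. Moreover,
\[
|F_\sigma-e^{\ii M_\sigma}|\le\tfrac12\big(v-\langle M\rangle_\sigma\big),\qquad
\big|\bb E[e^{\ii M_T}-e^{\ii M_\sigma}]\big|\le\tfrac12\bb E\big[\langle M\rangle_T-\langle M\rangle_\sigma\big].
\]
Both $v-\langle M\rangle_\sigma$ and $\langle M\rangle_T-\langle M\rangle_\sigma$ are at most $|\langle M\rangle_T-v|+\epsilon^2$.
\end{proof}

We need these estimates from an arbitrary starting time $t$. Let $\Phi=Y_{t+T}\circ Y_t^{-1}$. Then $\Phi(y)=W_t+Y'_T(y-W_t)$, where $Y'$ is built from the moves $g_{t+1},g_{t+2},\dots$. So Proposition \ref{prop:two} holds for $\Phi$ in place of $Y_T$, conditionally on the past up to time $t$. In particular, if $f:\bb Z_n\to\bb R$ is determined by that past and $T\le An^3$, then
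\begin{equation}\label{eq:var}
\bb E\Big|\sum_yf(y)\big\{e_k(\Phi(y))-e^{-k^2\lambda_nT}e_k(y)\big\}\Big|^2\le\bb E\Big[4\|f\|_2^2+\frac{C(1+|k|)^3}{\sqrt n}\|f\|_1^2\Big].
\end{equation}
To see this, expand the square. Each brace has modulus at most $2$, and the off-diagonal terms are controlled by the proposition with $l=-k$ and $l=0$.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Let $\hat\pi_t(k)=\frac1n\sum_j\eta_0(j)e_k(Y_t(j))$. The $k$-th Fourier coefficient of the measure inside the norm has modulus $|\hat\pi_t(k)-e^{-k^2\lambda_nt}\hat\pi_0(k)|\le2$. The weights $(1+4\pi^2k^2)^{-m}$ are summable, so it is enough to treat a fixed $k$, and we let $C$ depend on $k$.

Put $T=\lfloor An^3\rfloor$ and $\mc M_t=\bb E[\hat\pi_T(k)\mid g_1,\dots,g_t]$. By Proposition \ref{prop:two} with $l=0$,
\[
\big|\mc M_t-e^{-k^2\lambda_n(T-t)}\hat\pi_t(k)\big|\le Cn^{-1/2}\qquad\text{for all }t\le T.
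\]
By \eqref{eq:var} with $f=\eta_0/n$ and Doob's inequality, $\bb E\max_{t\le T}|\mc M_t-\mc M_0|^2\le Cn^{-1/2}$. Since $\lambda_nT\le C$, we conclude that
\[
\bb E\max_{t\le T}\big|\hat\pi_t(k)-e^{-k^2\lambda_nt}\hat\pi_0(k)\big|^2\le Cn^{-1/2},
\]
uniformly in $\eta_0$.
\end{proof}

\section{Cutoff}\label{s4}

In this section we prove Theorem \ref{thm:cutoff}, assuming Proposition \ref{prop:key} below. Observe that $e^{-\lambda_nt_n}=(r+o(1))/\sqrt n$.

We first reduce item (1) to the case $N=1$ of (T). By \eqref{eq:defD}, replacing $p_n$ by $p_n^{*N}$ multiplies $D_n$ by $N$. So the case $N=1$ gives item (1) at the time $t'=N\lfloor t_n/N\rfloor$. Given $W_{t'}$ and the remaining $t_n-t'<N$ moves, we have $Y_{t_n}=\Phi\circ Y_{t'}$, where $\Phi$ is a fixed permutation which displaces at most $C$ sites by at most $C$. Such a $\Phi$ changes $Z$ by at most $Cn^{-3/2}$, so it changes $\nu_{n,r}$ by at most $Cn^{-3/2}$ in total variation. Item (1) at time $t_n$ follows by convexity. In Sections \ref{ss:hidden}, \ref{ss:entropy} and \ref{s5} we therefore take $N=1$.

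\subsection{Hidden cards}\label{ss:hidden}
Fix $\ell\in\{1,\dots,n\}$. Independently of the shuffle, choose a uniform set $B$ of $\ell$ cards, which we call \emph{hidden}, and a uniform card $j_*\in B$. We observe the rotation and the other cards:
\[
\mc G_t=\sigma\big(B,\ j_*,\ W_i,\ Y_i(j):\ i\le t,\ j\notin B\big).
\]
The set $B_t=Y_t(B)$ is $\mc G_t$-measurable. For each $t$ it is a uniform subset of $\bb Z_n$ of size $\ell$. For a function $f$ on such a set we write
\[
\|f\|^2=\frac1\ell\sum_y|f(y)|^2,\qquad\hat f(k)=\frac1\ell\sum_yf(y)e_k(y).
\]
The conditional law of the card $j_*$ is described by
\[
h_t(y)=\ell\,\bb P\big(Y_t(j_*)=y\mid\mc G_t\big)-1,\qquad y\in B_t .
\]
Note that $\hat h_t(0)=0$, that $\|h_t\|^2\le\ell$, and that $|\hat h_t(k)|\le\min\{2,\|h_t\|\}$.

\begin{proposition}\label{prop:key}
Let $f_*(y)=2rn^{-1/2}\cos(2\pi(y-j_*)/n)$ for $y\in B_{t_n}$. There is $\delta\in(0,1/4)$ such that
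\begin{enumerate}
\item $\sum_{\ell\le n^\delta}\bb E\|h_{t_n}\|^2\to0$;
\item uniformly in $n^\delta<\ell\le n$, we have $n\,\bb E\|h_{t_n}\|^2\to2r^2$ and $n\,\bb E\|h_{t_n}-f_*\|^2\to0$.
\end{enumerate}
\end{proposition}

We also need the law of $Z$ in equilibrium.

\begin{lemma}\label{lem:Z}
Under $U_n$, the variable $Z$ converges in law to $G$, and $\sup_nE_{U_n}[e^{u|Z|}]<\infty$ for every $u>0$. In particular $E_{U_n}[e^{2r\re Z}]\to e^{r^2}$.
\end{lemma}

\begin{proof}
We invoke Hoeffding's combinatorial central limit theorem \cite{H51}. Suppose that real $n\times n$ arrays $\alpha_n$ have zero row and column sums, have entries $O(n^{-1/2})$, and satisfy $\frac1n\sum_{j,x}\alpha_n(j,x)^2\to v>0$. Then, under $U_n$, the sum $\sum_j\alpha_n(j,y(j))$ converges in law to a centred Gaussian of variance $v$. For $z\in\bb C\setminus\{0\}$ this applies to $\re(\bar zZ)$ with $v=|z|^2/2$, which proves the convergence.

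A transposition changes $Z$ by at most $4/\sqrt n$. Revealing $y(1),y(2),\dots$ in turn thus produces a martingale with increments bounded by $4/\sqrt n$. The exponential moments follow from Azuma's inequality.
\end{proof}

\subsection{The entropy of the deck}\label{ss:entropy}
Write $t=t_n$ and $\mu=\Law(Y_t\mid W_t)$, and let $H$ denote the relative entropy. Fix an ordering $j_1,\dots,j_n$ of the cards. By the chain rule, $\bb EH(\mu\,|\,U_n)$ is a sum of $n$ terms. The $\ell$-th term is the mean entropy of the law of $Y_t(j_\ell)$, given $W_t$ and $Y_t(j_{\ell+1}),\dots,Y_t(j_n)$, relative to the uniform law on the $\ell$ remaining sites. By convexity, it can only increase if we condition on the whole trajectories of $W$ and of the cards $j_{\ell+1},\dots,j_n$. Averaging over the orderings, we get
\[
\bb EH(\mu\,|\,U_n)\le\sum_{\ell=1}^n\bb E\Big[\frac1\ell\sum_{y\in B_t}\phi(h_t(y))\Big],\qquad\phi(u)=(1+u)\log(1+u)-u .
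\]
We have $\phi(u)\le u^2$ for all $u\ge-1$. So the terms with $\ell\le n^\delta$ contribute $o(1)$, by Proposition \ref{prop:key}(1).

Given $\epsilon>0$, choose $\epsilon'>0$ such that $\phi(u)\le\frac{1+\epsilon}2u^2$ for $|u|\le\epsilon'$. For large $n$ we have $|f_*|\le\epsilon'/2$, and then $|h_t|\le2|h_t-f_*|$ wherever $|h_t|>\epsilon'$. Hence
\[
\phi(h_t)\le\tfrac{1+\epsilon}2h_t^2+4(h_t-f_*)^2 .
\]
Using Proposition \ref{prop:key}(2) and letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:ent}
\limsup_{n\to\infty}\bb EH(\mu\,|\,U_n)\le r^2 .
\end{equation}

Next take $\ell=n$. Then $\hat f_*(1)=rn^{-1/2}e_1(j_*)$, and the same proposition gives
\[
\bb EZ(Y_t)=\sqrt n\,\bb E\big[e_1(Y_t(j_*)-j_*)\big]=\sqrt n\,\bb E\big[\hat h_t(1)e_{-1}(j_*)\big]\longrightarrow r .
\]
Together with \eqref{eq:ent} and Lemma \ref{lem:Z}, this shows that
\[
\bb EH(\mu\,|\,\nu_{n,r})=\bb EH(\mu\,|\,U_n)-2r\re\bb EZ(Y_t)+\log E_{U_n}[e^{2r\re Z}]\le r^2-2r^2+r^2+o(1).
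\]
Item (1) of Theorem \ref{thm:cutoff} now follows from Pinsker's inequality.

\subsection{The profile}
Recall that $X_t=Y_t-W_t$, and note that $Z(x+w)=e_1(w)Z(x)$ for $x\in S_n$ and $w\in\bb Z$. By item (1) and Lemma \ref{lem:Z}, the density of $X_{t_n}$ with respect to $U_n$ is within $o(1)$, in $L^1(U_n)$, of
\begin{equation}\label{eq:dens}
x\longmapsto e^{-r^2}\,\bb E\exp\big\{2r\re\big(e_1(W_{t_n})Z(x)\big)\big\}.
\end{equation}
If $W_{t_n}$ is deterministic, Lemma \ref{lem:Z} and the rotation invariance of $U_n$ give
\[
\mathfrak d_n(t_n)\longrightarrow\tfrac12\bb E\big|e^{2r\re G-r^2}-1\big|=\erf(r/2).
\]
This is item (2).

Suppose that $\omega$ is not constant on the support of $p$. For each fixed $k\neq0$ we then have $|\bb Ee_k(W_t)|^2\le(1-C^{-1}n^{-2})^t$, so $e_1(W_{t_n})$ converges in law to the uniform measure on the unit circle. Therefore $\bb E\exp\{2r\re(e_1(W_{t_n})z)\}$ converges to $I_0(2r|z|)$, locally uniformly in $z$, and it is bounded by $e^{2r|z|}$. By Lemma \ref{lem:Z}, the function \eqref{eq:dens} is within $o(1)$ of $e^{-r^2}I_0(2r|Z|)$ in $L^1(U_n)$. Since $|G|^2$ is exponential with mean one, item (3) follows.

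In general, \eqref{eq:dens} is a mixture of rotations of a single function, so convexity gives $\limsup\mathfrak d_n(t_n)\le\erf(r/2)$. Rotating the deck by an independent uniform amount does not increase its distance to $U_n$, and it makes $W_{t_n}$ uniform modulo $n$ in \eqref{eq:dens}. The previous paragraph then gives $\liminf\mathfrak d_n(t_n)\ge\Psi(r)$. Since $\mathfrak d_n$ is non-increasing, item (4) follows. \qed

\section{Proof of Proposition \ref{prop:key}}\label{s5}

We show that the low Fourier modes of $h_t$ follow the heat equation, and that the rest of $h_t$ is quickly averaged out. Then we combine the two facts. Write $\lambda=\lambda_n$ and $\mc N_t=(\bb E\|h_t\|^2)^{1/2}$. No constant below depends on $\ell$.

\subsection{The low modes}
Fix $t,T\ge0$ and let $\Phi=Y_{t+T}\circ Y_t^{-1}$. For a $\mc G_t$-measurable function $f$ on $B_t$, define
\[
\mc Kf(z)=\bb E\big[f(\Phi^{-1}(z))\mid\mc G_{t+T}\big],\qquad z\in B_{t+T}.
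\]
Since $\Phi(B_t)=B_{t+T}$, Jensen's inequality gives $\|\mc Kf\|\le\|f\|$. We claim that
\begin{equation}\label{eq:filter}
h_{t+T}=\mc Kh_t .
\end{equation}
Indeed, let $\mc G'$ be generated by $\mc G_t$ and $g_{t+1},\dots,g_{t+T}$. It contains $\mc G_{t+T}$ and it determines $\Phi$. By independence, $Y_t(j_*)$ has the same conditional law given $\mc G'$ as given $\mc G_t$. So \eqref{eq:filter} follows by conditioning first on $\mc G'$.

By \eqref{eq:filter}, $\hat h_{t+T}(k)$ is the conditional expectation of $\frac1\ell\sum_yh_t(y)e_k(\Phi(y))$ given $\mc G_{t+T}$. Jensen's inequality and \eqref{eq:var} with $f=h_t/\ell$ yield, for $T\le n^3$,
\begin{equation}\label{eq:low}
\bb E\big|\hat h_{t+T}(k)-e^{-k^2\lambda T}\hat h_t(k)\big|^2\le C\Big(\frac1\ell+\frac{(1+|k|)^3}{\sqrt n}\Big)\mc N_t^2 .
\end{equation}

\subsection{Meetings and smoothing}
Write $\tau_*=(x_*\;y_*)$, and enlarge $\rho$ so that $|x_*|,|y_*|\le\rho$. Choose $\alpha>0$ such that $p_n(g_*)\ge\alpha$ and $p_n(g_*\tau_*)\ge\alpha$ for large $n$. We may generate the moves as follows. Each step is \emph{marked} with probability $2\alpha$. At a marked step, a fair coin chooses between $g_*$ and $g_*\tau_*$. At an unmarked step, the move is drawn from the remaining part of $p_n$, normalized.

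Two cards \emph{meet} at a step if the step is marked and, just before it, they occupy the positions $x_*$ and $y_*$ of the deck, in either order. Let $\zeta$ be the first step at which they meet.

\begin{lemma}\label{lem:meet}
For two cards starting at $x\ne y$, we have $\bb E_{x,y}[\zeta]\le Cn^{5/2}|x-y|^{1/2}$.
\end{lemma}

\begin{proof}
Let $v(z)=\bb E_z[\zeta]$ for $z\in\Lambda_2$, which is finite by irreducibility, and let $z_*=(x_*,y_*)$. Conditioning on the first step,
\[
(I-P)v(z)=1-\alpha\big\{v(g_*z)+v(g_*\tau_*z)\big\}\mathbf 1\big\{z\in\{z_*,\tau_*z_*\}\big\}.
\]
Summing over $z$ gives $\alpha v(g_*z_*)\le n^2$. Multiplying by $v$ and summing gives $\mc E(v)\le n^2\max v$. Thus, by \eqref{eq:path},
\[
v(z)\le Cn^2+Cn\big(\dist(z,g_*z_*)\max v\big)^{1/2}.
\]
The diameter is at most $Cn$, so $\max v\le Cn^3$. Inserting this bound and using \eqref{eq:dist}, we obtain the lemma when $|x|\le\rho$. By symmetry it also holds when $|y|\le\rho$.

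In general, wait until one of the two cards enters $[-\rho,\rho]$. Up to that time they cannot meet, and their difference does not change. The waiting time is at most the time that the first card needs to hit $0$. By optional stopping, the mean of the latter is $\psi(x)-\psi(0)$, where $(I-P)\psi=1-n\mathbf 1_{\{0\}}$ on $\Lambda_1$. This is at most $Cn^2$ by Lemma \ref{lem:poisson}.
\end{proof}

Consider a partition of $\bb T$ into $J\ge1$ half-open arcs of length $1/J$, and identify $y\in\bb Z_n$ with $y/n$. For $f$ on $B_t$, let $\Pi f(y)$ be the average of $f$ over the points of $B_t$ in the arc containing $y$. Put
\[
\epsilon(J,T)=\max\big\{\bb P_{x,y}(\zeta>T):\ 0<|x-y|\le n/J\big\}.
\]

\begin{lemma}\label{lem:smooth}
For all $t,T\ge0$ and every such partition,
\[
\mc N_{t+T}\le\big(\bb E\|\Pi h_t\|^2\big)^{1/2}+2\,\epsilon(J,T)^{1/2}\mc N_t .
\]
\end{lemma}

\begin{proof}
We work conditionally on $\mc G_t$. Let $\iota$ be an involution of $B_t$ which preserves each arc, and let $f=h_t-h_t\circ\iota$. Then $f\circ\iota=-f$ and $\|f\|\le2\|h_t\|$. For $y\ne\iota y$, let $E_y=E_{\iota y}$ be the event that the two cards which are at $y$ and $\iota y$ in the moving frame at time $t$ meet during the steps $t+1,\dots,t+T$. For $y=\iota y$ we have $f(y)=0$, and we let $E_y$ be the sure event. Distances are the same in the two frames, so $\bb P(E_y^c\mid\mc G_t)\le\epsilon(J,T)$.

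For $y\neq\iota y$, on the event $E_y$, reverse the coin of the first meeting of these two cards. This is a measure-preserving involution of $E_y$, and it exchanges $\Phi(y)$ with $\Phi(\iota y)$. It changes neither the trajectory of $W$, because $\omega(g_*)=\omega(g_*\tau_*)$, nor that of any other card. It therefore preserves every event in $\mc G_{t+T}$, and for all $z$
\[
\bb P\big(\Phi(y)=z,\,E_y\mid\mc G_{t+T}\big)=\bb P\big(\Phi(\iota y)=z,\,E_y\mid\mc G_{t+T}\big).
\]
Since $f(\iota y)=-f(y)$, these contributions to $\mc Kf(z)$ cancel, and
\[
\mc Kf(z)=\bb E\Big[\sum_{y\in B_t}f(y)\mathbf 1\{\Phi(y)=z\}\mathbf 1_{E_y^c}\,\Big|\,\mc G_{t+T}\Big].
\]
At most one term of the sum is nonzero. Applying Jensen's inequality and summing over $z$, we get
\begin{equation}\label{eq:anti}
\bb E\big[\|\mc Kf\|^2\mid\mc G_t\big]\le\frac1\ell\sum_{y\in B_t}f(y)^2\,\bb P(E_y^c\mid\mc G_t)\le4\epsilon(J,T)\|h_t\|^2 .
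\end{equation}

Now we average over $\iota$. In each arc, label the points of $B_t$ by a cyclic group, and let $\iota$ act as $i\mapsto i_0-i$ with $i_0$ uniform. Then $\iota y$ is uniform among the points of $B_t$ in the arc of $y$, so the average of $h_t-h_t\circ\iota$ is $h_t-\Pi h_t$. By convexity, \eqref{eq:anti} also holds for $f=h_t-\Pi h_t$. The lemma follows from \eqref{eq:filter}, the triangle inequality and the bound $\|\mc K\Pi h_t\|\le\|\Pi h_t\|$.
\end{proof}

\subsection{Few hidden cards}
By Lemma \ref{lem:meet} and Markov's inequality, any two cards meet within $Cn^3$ steps with probability at least $1/2$. Since $t_n\ge C^{-1}n^3\log n$, the Markov property gives $\epsilon(1,t_n)\le n^{-3\delta}$ for some $\delta\in(0,1/4)$, which we now fix. Apply Lemma \ref{lem:smooth} with $t=0$, $T=t_n$ and $J=1$, in which case $\Pi h_0=0$. We obtain $\mc N_{t_n}^2\le4\ell n^{-3\delta}$. The sum over $\ell\le n^\delta$ is at most $4n^{-\delta}$, which proves item (1).

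\subsection{Many hidden cards}
From now on $\ell>n^\delta$. We choose
\[
L=\lceil\log n\rceil,\qquad T=\lfloor n^3/L^2\rfloor,\qquad J=L^8,\qquad K=L^{18},
\]
and we define $\mc L_t\ge0$ by $\mc L_t^2=\sum_{0<|k|\le K}\bb E|\hat h_t(k)|^2$. Note that $\mc L_t\le3L^9$ and $\lambda T\le CL^{-2}$.

\begin{lemma}\label{lem:step}
For all $t\ge0$, we have $\mc N_{t+T}\le(1+C/L)\mc L_t+(C/L)\mc N_t+n^{-10}$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:meet} gives $\epsilon(J,T)\le Cn^3J^{-1/2}/T\le CL^{-2}$. By Lemma \ref{lem:smooth}, it remains to bound $\bb E\|\Pi h_t\|^2$ for one partition of our choice. For $u\in\bb T$, let $\Pi_u$ correspond to the partition with an endpoint at $u$.

Call $B_t$ \emph{good} if every half-open arc of length $1/J$ contains at least $\ell/((1+1/L)J)$ of its points. A uniform sample of size $\ell$, drawn without replacement, satisfies Hoeffding's bound \cite{H63}: the number of its points in a given set falls short of the mean by $x$ or more with probability at most $e^{-2x^2/\ell}$. We apply this with $x=\ell/(3LJ)$ to the $n$ intervals of $\lfloor n/J\rfloor$ consecutive sites. As $\ell>n^\delta$, the set $B_t$ is good with probability at least $1-n^{-30}$. If it is not good, we use $\|\Pi_uh_t\|^2\le n$.

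Suppose that $B_t$ is good, and let $\gamma=\frac1\ell\sum_{y\in B_t}h_t(y)\delta_{y/n}$. Summing over the arcs $\mc I$ of the partition,
\[
\|\Pi_uh_t\|^2=\sum_{\mc I}\frac\ell{|B_t\cap\mc I|}\,\gamma(\mc I)^2\le\Big(1+\frac1L\Big)J\sum_{\mc I}\gamma(\mc I)^2 .
\]
By Parseval's identity and $\hat h_t(0)=0$, the average of $J\sum_{\mc I}\gamma(\mc I)^2$ over $u$ equals
\[
J^2\int_{\bb T}\gamma\big([u,u+\tfrac1J)\big)^2du=\sum_{k\ne0}\Big(\frac{\sin(\pi k/J)}{\pi k/J}\Big)^2|\hat h_t(k)|^2\le\sum_{0<|k|\le K}|\hat h_t(k)|^2+\frac{J^2}K\|h_t\|^2 .
\]
Since $J^2/K=L^{-2}$, there is a deterministic $u$ such that
\[
\bb E\|\Pi_uh_t\|^2\le(1+1/L)\big(\mc L_t^2+L^{-2}\mc N_t^2\big)+n^{-29}.\qedhere
\]
\end{proof}

Consider the times $s_i=s_0+iT$ for $0\le i\le i_*$, where $s_0\in[0,T)$ and $s_{i_*}=t_n$. Then $2L\le i_*\le CL^3$. We iterate Lemma \ref{lem:step} $L$ times. Since $\mc N_t\le\sqrt n$ and $(C/L)^L$ is smaller than any power of $1/n$, we obtain
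\begin{equation}\label{eq:NL}
\mc N_{s_i}\le(1+C/L)\max_{i-L\le i'<i}\mc L_{s_{i'}}+n^{-9},\qquad L\le i\le i_* .
\end{equation}
Let
\[
\mc A=\max_{L\le i\le i_*}e^{\lambda s_i}\mc N_{s_i}.
\]
For $|k|\le K$, the right side of \eqref{eq:low} is at most $n^{-2\delta/3}\mc N_t^2$. Iterating \eqref{eq:low} from time $s_L$, we find that for $0<|k|\le K$ and $L\le i\le i_*$,
\begin{equation}\label{eq:duh}
\begin{split}
\big\|\hat h_{s_i}(k)-e^{-k^2\lambda(s_i-s_L)}\hat h_{s_L}(k)\big\|_{L^2(\bb P)}
&\le n^{-\delta/3}\sum_{i'=L}^{i-1}e^{-\lambda(s_i-s_{i'+1})}\mc N_{s_{i'}}\\
&\le CL^3n^{-\delta/3}\mc A\,e^{-\lambda s_i}.
\end{split}
\end{equation}

We first bound $\mc A$. Since $\lambda s_L\le C/L$ and $\mc L_t\le3L^9$, \eqref{eq:duh} gives
\[
e^{\lambda s_i}\mc L_{s_i}\le CL^9+CL^{12}n^{-\delta/3}\mc A
\]
for $L\le i\le i_*$, and the same bound is immediate for $i<L$. Insert this into \eqref{eq:NL}, using $\lambda LT\le C/L$ and $e^{\lambda t_n}\le C\sqrt n$. The result is $\mc A\le CL^9+CL^{12}n^{-\delta/3}\mc A$, whence $\mc A\le CL^9$. So the right side of \eqref{eq:duh} is at most $n^{-\delta/4}e^{-\lambda s_i}$.

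Next we identify the first mode at time $s_L$. The variance formula for sampling without replacement gives
\begin{equation}\label{eq:sample}
\bb E\Big|\frac1\ell\sum_{y\in B_t}e_k(y)\Big|^2\le\frac1\ell,\qquad k=1,2 .
\end{equation}
By Proposition \ref{prop:two} with $l=0$,
\[
\bb E\big|e_1(Y_{s_L}(j_*))-e_1(j_*)\big|^2\le2\lambda s_L+Cn^{-1/2}\le C/L .
\]
Since $\hat h_t(1)=\bb E[e_1(Y_t(j_*))\mid\mc G_t]-\frac1\ell\sum_{y\in B_t}e_1(y)$, it follows that $\hat h_{s_L}(1)-e_1(j_*)\to0$ in $L^2(\bb P)$.

Finally, let $i_*-L\le i\le i_*$. Then $e^{-\lambda(s_i-s_L)}=(r+o(1))/\sqrt n$, uniformly in $i$ and $\ell$. From \eqref{eq:duh} we get
\begin{equation}\label{eq:modes}
\bb E\big|\sqrt n\,\hat h_{s_i}(1)-re_1(j_*)\big|^2\to0,\qquad
n\sum_{2\le|k|\le K}\bb E|\hat h_{s_i}(k)|^2\le CK\big(n^{-3}+n^{-\delta/2}\big)\to0 .
\end{equation}
As $h$ is real, $|\hat h(-1)|=|\hat h(1)|$, and so $n\mc L_{s_i}^2\to2r^2$. By \eqref{eq:NL},
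\[
\limsup_{n\to\infty}n\,\bb E\|h_{t_n}\|^2\le2r^2 .
\]
On the other hand, \eqref{eq:sample} with $k=2$ gives $n\,\bb E\|f_*\|^2\to2r^2$, and \eqref{eq:modes} gives
\[
n\,\bb E\Big[\frac1\ell\sum_{y\in B_{t_n}}h_{t_n}(y)f_*(y)\Big]=2r\sqrt n\,\re\bb E\big[\hat h_{t_n}(1)e_{-1}(j_*)\big]\longrightarrow2r^2 .
\]
Expanding the square, we conclude that $n\,\bb E\|h_{t_n}-f_*\|^2\to0$, and hence that $n\,\bb E\|h_{t_n}\|^2\to2r^2$. All these limits are uniform in $n^\delta<\ell\le n$, so item (2) is proved. \qed

\section{Proof of Corollaries \ref{cor:cont} and \ref{cor:disc}}\label{s6}

We begin with the diffusion coefficient of the four-parameter family.

\begin{lemma}\label{lem:D}
Suppose that $p_n$ gives the masses $a_n,b_n,c_n,d_n$ to the moves \eqref{eq:moves} and the remaining mass to the identity, and that the limits satisfy $(a+d)(b+c)>0$. Then \emph{(G)} holds and $D_n=\mathbf D(a_n,b_n,c_n,d_n)+O(1/n)$.
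\end{lemma}

\begin{proof}
The support of $p$ contains one of $R^{\pm1}$ and one of $R\tau$ and $(1\;2)$, so (G) holds. We drop the index $n$ from the masses, and we put $q=a+b$ and $u_x=\chi(x)-\chi(x-1)$. Then $\xi_R(x)=-u_x$ and $\xi_{R^{-1}}(x)=u_{x+1}$. The function $\xi_{(1\,2)}$ vanishes except for $\xi_{(1\,2)}(1)=-\xi_{(1\,2)}(2)=1+u_2$. The function $\xi_{R\tau}$ agrees with $\xi_R$ except for $\xi_{R\tau}(0)=1$ and $\xi_{R\tau}(1)=-(1+u_0+u_1)$. The equations $\sum_gp_n(g)\xi_g(x)=0$ at $x=0,1,2$ read
\begin{equation}\label{eq:system}
cu_1=bu_0-a,\qquad au_0+qu_1=-a+cu_2+d(1+u_2),\qquad qu_2+d(1+u_2)=cu_3,
\end{equation}
and the remaining ones are $qu_x=cu_{x+1}$ for $3\le x\le n-1$. Lemma \ref{lem:corr} and the identity $\mc E(\chi)=\sum_xV(x)\chi(x)$ give, respectively,
\begin{align*}
D_n&=\tfrac{q+c}2\|u\|_2^2+a(1+u_0)(1+u_1)+d(1+u_2)^2,\\
-au_1-du_2&=\tfrac{q+c}2\|u\|_2^2+au_0u_1+du_2^2 .
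\end{align*}
Subtracting, we find $D_n=a(1+u_0)+d(1+u_2)$.

If $q\ge c$, then $|u_x|$ is non-decreasing for $3\le x\le n$, so $|u_3|\le|u_{\lfloor n/2\rfloor}|\le C/n$ by \eqref{eq:decay}. Solving \eqref{eq:system}, we get, up to $O(1/n)$,
\[
1+u_2=\frac q{q+d},\qquad u_0=\frac{q-c}{ac+bq}\Big(a+\frac{cd}{q+d}\Big).
\]
If $q\le c$, then in the same way $|u_0|\le C/n$, and up to $O(1/n)$,
\[
u_1=-\frac ac,\qquad 1+u_2=\frac1{c+d}\Big(c+\frac{a(c-q)}c\Big).
\]
In each case the denominators stay away from zero, because the limits are nondegenerate. This gives \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Let $p_n$ give the masses $a_n/5,\dots,d_n/5$ to the moves \eqref{eq:moves} and the remaining mass, at least $1/5$, to the identity. The continuous-time shuffle is this local shuffle run at the jumps of a Poisson process of rate $5$. Since $\mathbf D$ is homogeneous of degree one, Lemma \ref{lem:D} gives $5D_n=\mathbf D(a_n,b_n,c_n,d_n)+O(1/n)$. Part (1) follows from Theorem \ref{thm:hydro}, the law of large numbers for the Poisson process, and the strong continuity of the heat semigroup in $\|\cdot\|_{-m}$.

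For part (2) we check (T) with $N=2$. The support of $p^{*2}$ contains that of $p$, so it generates $\bb G$. If $d>0$, it contains $\mathrm{id}$ and $(1\;2)$. If $d=0$, then $a>0$, and it contains either $R$ and $R\tau$ (when $b>0$) or $\mathrm{id}$ and $R^{-1}R\tau=\tau$ (when $c>0$). Also, $\omega$ is not constant on the support of $p$.

At the time $t$ in the statement, the number of jumps is within $n^2$ of $5t$ with probability tending to one. Theorem \ref{thm:cutoff}(3) applies to every sequence of integers in that range, and hence holds uniformly over it. The law of the deck is therefore within $o(1)$ of $\bar\nu_{n,e^{-s}}$, whose distance to $U_n$ tends to $\Psi(e^{-s})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
In all three examples (T) holds with $N=1$, through the pair $\mathrm{id},(1\;2)$ in the first and the pair $R,R\tau$ in the other two. The function $\omega$ is not constant in the first example, and it equals $1$ in the other two. By Theorem \ref{thm:cutoff}, it suffices to show that $D_n=D+O(1/n)$. For items (1) and (2) this is Lemma \ref{lem:D}.

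For item (3), follow the top card until it returns to the top. After one step it is uniform on the bottom $k$ positions. From position $n-i$, with $0\le i<k$, it moves up with probability $(i+1)/k$ and otherwise stays. Consequently, if it is uniform on these positions, then it leaves them at the next step with probability $1/k$, and otherwise it is again uniform on them. The time $\sigma$ that it spends there is thus geometric, with mean $k$ and variance $k(k-1)$.

The return time is $n-k+\sigma$. During this time the card goes once around the deck, so the martingale \eqref{eq:mart} increases by $(n-k+\sigma)-n=\sigma-k$. The stationary measure is uniform, so each position is visited once on average in an excursion. Optional stopping now gives
\[
k(k-1)=\bb E\big[(\sigma-k)^2\big]=\sum_x\Gamma(x)=2D_n .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aldous} D. Aldous, \emph{Random walks on finite groups and rapidly mixing Markov chains}, S\'eminaire de Probabilit\'es XVII, Lecture Notes in Math. 986, Springer, 1983, 243--297.

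\bibitem{Defant} C. Defant, \emph{Cutoff for the adjacent transposition shuffle on a cycle}, arXiv:2609.40076, 2026.

\bibitem{Diaconis} P. Diaconis, \emph{Group representations in probability and statistics}, IMS, Hayward, 1988.

\bibitem{DSC93} P. Diaconis and L. Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. 21 (1993), 2131--2156.

\bibitem{DSC95} P. Diaconis and L. Saloff-Coste, \emph{Random walks on finite groups: a survey of analytic techniques}, Probability measures on groups and related structures XI, World Scientific, 1995, 44--75.

\bibitem{Goel} S. Goel, \emph{Analysis of top to bottom-$k$ shuffles}, Ann. Appl. Probab. 16 (2006), 30--55.

\bibitem{GJMMe} P. Gon\c calves, M. Jara, R. Marinho and O. Menezes, \emph{Sharp convergence to equilibrium for the SSEP with reservoirs}, arXiv:2110.06353, 2021.

\bibitem{GJMM} P. Gon\c calves, M. Jara, R. Marinho and D. Moreira, \emph{Scaling limits for Rudvalis card shuffles}, arXiv:2209.10213, 2022.

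\bibitem{Hildebrand} M. Hildebrand, \emph{Rates of convergence of some random processes on finite groups}, Ph.D. thesis, Harvard University, 1990.

\bibitem{H51} W. Hoeffding, \emph{A combinatorial central limit theorem}, Ann. Math. Statist. 22 (1951), 558--566.

\bibitem{H63} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{Jiang} Y. Jiang, \emph{Cutoff and a Gaussian-shift profile for the Rudvalis shuffle}, arXiv:2611.01597, 2026.

\bibitem{JiangOver} Y. Jiang, \emph{Cutoff for the overhand shuffle}, arXiv:2610.00137, 2026.

\bibitem{Jonasson} J. Jonasson, \emph{Biased random-to-top shuffling}, Ann. Appl. Probab. 16 (2006), 1034--1058.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.

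\bibitem{Lacoin} H. Lacoin, \emph{The cutoff profile for the simple exclusion process on the circle}, Ann. Probab. 44 (2016), 3399--3430.

\bibitem{Morris} B. Morris, \emph{The mixing time for simple exclusion}, Ann. Appl. Probab. 16 (2006), 615--635.

\bibitem{Wilson} D. B. Wilson, \emph{Mixing time of the Rudvalis shuffle}, Electron. Commun. Probab. 8 (2003), 77--85.

\end{thebibliography}

\end{document}
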